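\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Logarithmically many random coefficients]
{Irreducible polynomials with logarithmically many random coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take any monic integer polynomial of degree $n$ and height $n^{O(1)}$, and
replace its first and last $\lceil(\log n)/21\rceil$ non-leading
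coefficients by independent uniform elements of $\{1,\ldots,210\}$. We prove
that the result is irreducible with probability tending to $1$, and that this
is false with $22$ in place of $21$. For general bounded non-degenerate laws,
the threshold is at entropy $\frac12\log n$. The proofs are unconditional.
\end{abstract}

\maketitle

\section{Introduction}
An integer polynomial
\[
f(X)=X^n+\sum_{i=0}^{n-1}\zeta_iX^i
\]
chosen at random is expected to be irreducible over $\QQ$. When $n$ is fixed
and the coefficients range over a growing interval this is classical, and
even the Galois group is well understood \cite{vdW,Bh}.

Progress was slower in the \emph{restricted coefficients model}, where the
$\zeta_i$ are i.i.d.\ with a fixed law, $\zeta_0\neq0$, and $n\to\infty$.
Odlyzko and Poonen \cite{OP} conjectured that for $0,1$ coefficients $f$ is
irreducible with high probability, and Konyagin \cite{Kon} excluded factors
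of degree below $cn/\log n$. Bary-Soroker and Kozma \cite{BK} proved
irreducibility for the uniform law on $\{1,\ldots,L\}$ when $L$ has four
distinct prime factors. Together with Koukoulopoulos \cite{BKK}, they then
treated all intervals of at least $35$ integers. Breuillard and Varj\'u
\cite{BV} treated every finitely supported non-degenerate law, assuming the
Riemann hypothesis for Dedekind zeta functions. See \cite{BHKP} for $\pm1$
coefficients and special degrees, and \cite{BBK} for the Galois group.
Recently Kogler \cite{Kog} proved the Odlyzko--Poonen conjecture
unconditionally, by an argument whose main step is specific to $0,1$
coefficients.

In all these results the entropy of $f$ is of order $n$. We show that almost
all the coefficients may be prescribed by an adversary, and we determine how
much entropy is really needed.

Fix $L\ge1$ and $0<\beta<1$. An integer random variable $\zeta$ is
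\emph{admissible} if $|\zeta|\le L$ and $\PP(\zeta=a)\le\beta$ for all $a$.
For $I\subseteq\{0,\ldots,n-1\}$, we say that $f$ is \emph{random on $I$} if
the $\zeta_i$ with $i\in I$ are independent and admissible, not necessarily
with the same law, and the other $\zeta_i$ are fixed integers. Let
$\Ent(f)=\sum_{i\in I}\Ent(\zeta_i)$ be the Shannon entropy of $f$
(logarithms are natural). For $k\le n/2$ put
\[
E_k=\{0,\ldots,k-1\}\cup\{n-k,\ldots,n-1\}.
\]

\begin{theorem}\label{thm:main}
There are $K=K(\beta)$ and an absolute constant $B_0$ such that the following
holds for all $\eps,B>0$ and all large $n$, with $C=C(L,\beta,\eps,B)$.
\begin{enumerate}
\item[(a)] Let $f$ be random on $I\supseteq E_k$, where
$k\ge K\log n/\log\log n$, with arbitrary fixed coefficients in
$[-n^B,n^B]$. If $\Ent(f)\ge(\frac12+\eps)\log n$, then
\[
\PP(f\text{ is reducible and }\zeta_0\ne0)\le C/\sqrt k.
\]
\item[(b)] Given any $I$ and any admissible laws with
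$\Ent(f)\le(\frac12-\eps)\log n$, one can choose the fixed coefficients in
$[-n^{B_0},n^{B_0}]$ so that
\[
\PP(f\text{ is irreducible})\le C/\log n.
\]
\end{enumerate}
\end{theorem}

The statement in the abstract follows, since $21<4\log210<22$. When all the
coefficients are random, part (a) gives the irreducibility theorem of
\cite{BK} for every $L\ge2$, and indeed for all admissible laws, with error
$O(n^{-1/2})$. The rate $k^{-1/2}$ cannot be improved in general, because of
the event $f(-1)=0$. The assumption on the location of $I$ cannot simply be
deleted, as we show in \S\ref{sec:open}.

The threshold $\frac12\log n$ is due entirely to cyclotomic factors. Call a
monic irreducible polynomial in $\ZZ[X]$ \emph{ordinary} if it is neither $X$
nor cyclotomic. For polynomial height, a power of $\log\log n$ random
coefficients already controls the ordinary factors.

\begin{theorem}\label{thm:ordinary}
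Let $f$ be random on $I\supseteq E_k$, with all coefficients in $[-H,H]$, and
put $\Lambda=\log((n+1)H)$. If $\Lambda\le n^{1/100}$ and
$k\ge(\log\Lambda)^{100}$, then
\[
\PP(f\text{ has exactly one ordinary factor, counted with multiplicity})
\ge1-Ce^{-k^c},
\]
where $c,C>0$ depend only on $L$ and $\beta$.
\end{theorem}

The proof does not reduce $f$ modulo primes, and it gives different jobs to
the two ends of $f$. The top coefficients create simple roots outside the
unit circle. The bottom coefficients then produce many polynomials which have
these same roots, up to extremely small errors. If many of them had an
irreducible factor of large degree at most $n/2$, a product of such factors
would have a non-zero discriminant smaller than $1$.

Section~\ref{sec:general} collects the standard tools, and may be consulted
as needed. Both theorems are proved in \S\ref{sec:proof}, starting with
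Theorem~\ref{thm:ordinary}. In \S\ref{sec:open} we discuss what we could not
prove.

\section{Generalities}\label{sec:general}
Positive constants $c,C$ may depend on $L$ and $\beta$, and $n$ is always
large. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of a polynomial are those of
its coefficient vector. Until the end of the proof of
Theorem~\ref{thm:ordinary} we assume
\begin{equation}\label{eq:range}
\log n\le\Lambda\le n^{1/100},\qquad (\log\Lambda)^{100}\le k\le n^{1/100}.
\end{equation}
In particular $k\to\infty$ with $n$. An event is \emph{rare} if its
probability is at most $C\exp(-ck^{1/50})$. By \eqref{eq:range}, a union of
$(k\Lambda)^{C}$ rare events is rare.

\subsection{Independent variables}
The Kolmogorov--Rogozin inequality \cite{Ro} says the following. Suppose that
none of $s$ independent real variables lies in any interval of length $1/5$
with probability greater than $\beta$. Then their sum lies in a given
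interval of length $r\ge1$ with probability at most $Cr/\sqrt s$.

Talagrand's inequality \cite{Ta} says that a convex function $F$ of
independent variables in $[-L,L]$, which is $\lambda$-Lipschitz for the
Euclidean norm, satisfies $\PP(|F-\EE F|\ge t)\le C\exp(-ct^2/\lambda^2)$.

\begin{lemma}\label{lem:gaps}
Let $\xi_1,\ldots,\xi_s$ be independent and admissible, and let $z,w\in\CC$
with $0<|z|\le1/(4L+1)$. Then
$\PP\big(|w+\sum_j\xi_jz^{j}|<\frac14|z|^{s}\big)\le\beta^s$.
\end{lemma}
\begin{proof}
Two values of $(\xi_1,\ldots,\xi_s)$ which first differ at $j$ give sums at
distance at least $|z|^j\big(1-2L|z|/(1-|z|)\big)\ge\frac12|z|^s$. So the
event contains at most one value.
\end{proof}

\subsection{Roots and Mahler measure}
Let $\mu(A)=\log|a|+\sum\log^+|\alpha|$ be the logarithmic Mahler measure of
$A=a\prod(X-\alpha)$. It is additive, non-negative on non-zero integer
polynomials, and at most $\log\|A\|_1$. By Dobrowolski's theorem \cite{Do},
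\begin{equation}\label{eq:dob}
\mu(A)\ge c/(\log 2d)^3\qquad\text{for $A$ ordinary of degree $d$.}
\end{equation}
We use the following box principle three times. Let $Q\in\ZZ[X]$ be monic and
squarefree, and cut $\CC$ into squares of side $\frac12$. If at each root of
$Q$ two integer polynomials take values in the same square, then $Q$ divides
their difference. This is because an algebraic integer whose conjugates all
have modulus less than $1$ is zero.

The next lemma and its method are due to Langevin and Mignotte, see
\cite{Mi}. Call $y\in\CC$ \emph{regular} if
$\big|\log|y|\big|\le n^{-1/2}$.

\begin{lemma}\label{lem:equi}
Let $A\in\ZZ[X]$ be monic and irreducible, of degree $d\in[n^{0.94},n]$, with
$\mu(A)\le\Lambda$. Then at most $2\Lambda\sqrt n$ of its roots are
irregular. If $\Theta$ is bounded by $\lambda$ and $\lambda$-Lipschitz on the
set of regular points, then
\[
\sum_{\substack{A(y)=0\\ y\text{ regular}}}\Theta(y)
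=\frac d{2\pi}\int_0^{2\pi}\Theta(e^{i\theta})\,d\theta+O(\lambda dn^{-0.3}).
\]
\end{lemma}
\begin{proof}
Since $|A(0)|\ge1$, we have $\sum_{A(y)=0}\big|\log|y|\big|\le2\Lambda$,
which gives the first claim. Put $r=\lceil d^{2/3}\rceil$ and
$T=\lceil e^{4d\Lambda/r}\rceil$. There are $(T+1)^{d+r}$ polynomials of
degree less than $d+r$ with coefficients in $\{0,\ldots,T\}$. Their values at
the roots of $A$ are described by $d$ real coordinates, and fall into at most
$(9nT)^de^{2d\Lambda}<(T+1)^{d+r}$ boxes. So $A$ has an integer multiple $R$
with $R(0)\ne0$, $\deg R<d+r$ and $\log\|R\|_1=O(d^{1/3}\Lambda)$.

By the Erd\H os--Tur\'an theorem \cite{ET}, the number of roots of $R$ in a
sector of angle $\theta$ is
$\theta\deg R/2\pi+O(\sqrt{\deg R\cdot\log\|R\|_1})$. Hence the number of
roots of $A$ there is $\theta d/2\pi+O(d^{2/3}\sqrt\Lambda)$, and
$d^{2/3}\sqrt\Lambda\le dn^{-0.3}$. Partial summation gives the formula for
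the sum of $\Theta(y/|y|)$ over all roots. Passing to the sum in the
statement costs $O(\lambda\Lambda\sqrt n)$.
\end{proof}

\begin{lemma}\label{lem:analytic}
Let $g$ be a polynomial with $g(0)=1$ and $\|g\|_1\le e^\Lambda$, and let
$1/k\le\delta\le1$. Then $g$ has at most $2\Lambda/\delta$ zeros $z_i$ in
$|z|\le e^{-\delta/2}$, and for $|z|\le e^{-\delta}$,
\[
\log|g(z)|=\sum_i\log|z-z_i|+u(z),\qquad |u(z)|+|\nabla u(z)|\le(k\Lambda)^C.
\]
\end{lemma}
\begin{proof}
The number of zeros is bounded by Jensen's formula. The function $u$ is
harmonic in $|z|<e^{-\delta/2}$, and $u(0)\ge0$. The maximum principle for
$g/\prod(z-z_i)$ in the unit disc gives
$u\le\Lambda+(2\Lambda/\delta)\log(4/\delta)$. Now apply Harnack's
inequality.
\end{proof}

\section{Roots that do not move}\label{sec:proof}
In the next three lemmas $f$ is random on $E_k$, and all its values satisfy
$\|f\|_1\le e^\Lambda$. We begin with small factors. As in \cite{Kon,BV}, the
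arithmetic input here is \eqref{eq:dob}.

\begin{lemma}\label{lem:small}
The event that $f$ has an ordinary factor of degree at most $n/\Lambda^6$ is
rare.
\end{lemma}
\begin{proof}
Condition on the $\zeta_i$ with $i\ge k$. We claim that fewer than
$q=\lceil\Lambda^{9/2}\rceil$ ordinary polynomials of degree at most
$n/\Lambda^6$ divide some value of $f$. Otherwise let $Q$ be the product of
$q$ of them, so that $\deg Q\le2n\Lambda^{-3/2}$. The polynomials
\[
F_a=X^a+\zeta_{n-1}X^{a-1}+\dots+\zeta_{n-a},\qquad 0\le a\le n-k,
\]
are not random, and $|F_a(\alpha)|\le e^\Lambda$ at every root $\alpha$ of
$Q$. This is clear if $|\alpha|\le1$. If $|\alpha|>1$, it follows from
$F_a(\alpha)=-\sum_{i<n-a}\zeta_i\alpha^{i-(n-a)}$, written for a value of
$f$ which vanishes at $\alpha$.

The values at the roots of $Q$ of the $2^{n-k+1}$ subset sums of the $F_a$
thus fall into at most $(5e^{2\Lambda})^{2\deg Q}=e^{O(n/\sqrt\Lambda)}$
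boxes. So $Q$ divides a non-trivial combination $R$ of the $F_a$ with
coefficients $0,\pm1$. The $F_a$ have different degrees, so $R\ne0$, and
$\mu(Q)\le\mu(R)\le2\Lambda$. But \eqref{eq:dob} gives
$\mu(Q)\ge c\Lambda^{3/2}$. This proves the claim.

It remains to see that $A\mid f$ is rare for each ordinary $A$. If
$\deg A\ge\sqrt k$, then on this event the lowest $\lfloor\sqrt k\rfloor$
coefficients are determined by the others, so its probability is at most
$\beta^{\lfloor\sqrt k\rfloor}$. Otherwise \eqref{eq:dob} gives a root
$\alpha$ of $A$ and an integer $b=O(k^{2/3})$ with $|\alpha|^b\ge4L+1$. Apply
Lemma~\ref{lem:gaps} to $\alpha^{-k}f(\alpha)$, with $z=\alpha^{-b}$ and
$\xi_j=\zeta_{k-jb}$. It gives the bound $\beta^{\lfloor k/b\rfloor}$.
\end{proof}

We turn to the roots outside the unit circle. Put
$N=\lfloor k^{1/4}\rfloor$, $\xi_j=\zeta_{n-j}$, and
\[
g(z)=z^nf(1/z)=1+\xi_1z+\xi_2z^2+\cdots.
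\]
In the next two lemmas we condition on everything except
$\xi_1,\ldots,\xi_k$. Let $|z|=e^{-\delta}$ with $1/(2N)\le\delta\le1$. Then
\begin{align}
\PP(|g(z)|\le r)&\le Cr\sqrt\delta &&(r\ge1),\label{eq:ball1}\\
\PP(|g(z)|\le e^{-s})&\le Ce^{-cs} &&(0\le s\le\sqrt k).\label{eq:ball2}
\end{align}
Indeed, for $j\le1/\delta$ the real or the imaginary part of $z^j$ exceeds
$\frac14$ in absolute value, so \eqref{eq:ball1} follows from the
Kolmogorov--Rogozin inequality. For \eqref{eq:ball2}, apply
Lemma~\ref{lem:gaps} to $z^b$ and $\xi_b,\xi_{2b},\ldots$, where
$b=\lceil\delta^{-1}\log(4L+1)\rceil$, and note that $|z|^b\ge c$. This uses
only indices $j=O(k^{3/4})$, so \eqref{eq:ball2} remains true if some terms
of degree greater than $k/2$ are deleted from $g$.

\begin{lemma}\label{lem:large roots}
Outside a rare event, there are at most $N$ roots of $f$, counted with
multiplicity and each of modulus at least $e^{1/N}$, whose product has
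modulus at least $c\sqrt N$.
\end{lemma}
\begin{proof}
Let $r_1\ge\dots\ge r_n$ be the numbers $\log^+|\alpha|$ for the roots
$\alpha$ of $f$. Let $1/N\le\delta\le2(\log N)/N$. Integrals and measures of
sets refer to the uniform probability on $|z|=e^{-\delta}$. We first show
that, outside a rare event,
\begin{equation}\label{eq:jensen}
\sum_i(r_i-\delta)^+=\int\log|g|\ge\tfrac12\log(1/\delta)-C,
\end{equation}
where the equality is Jensen's formula.

Put $\sigma=\delta^{-1/2}\in[k^{1/9},k^{1/8}]$, $\tau=\sqrt\sigma$ and
$J_\tau=\int\log(\tau+|g|)$. By \eqref{eq:ball1},
\[
\EE J_\tau\ge\log\sigma-C,\qquad
\EE(J_{2\tau}-J_\tau)\le\EE\int\frac{\tau}{\tau+|g|}
\le\frac{C\tau\log\sigma}\sigma\le\sigma^{-1/4}.
\]
Both $|w|/\tau$ and $|w|/\tau-\log(\tau+|w|)$ are convex and
$\tau^{-1}$-Lipschitz on $\CC$. By Parseval's identity, $J_\tau$ is therefore
a difference of two convex $\tau^{-1}$-Lipschitz functions of
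$(\xi_1,\ldots,\xi_k)$, and so is $J_{2\tau}$. By Talagrand's inequality,
outside a rare event both are within $\sigma^{-1/4}$ of their means. Then
$J_\tau\ge\log\sigma-C$, and the set $S=\{|g|\le\tau\}$ has measure
$|S|\le(J_{2\tau}-J_\tau)/\log\frac32\le C\sigma^{-1/4}$.

Let $S'=\{|g|\le\exp(-\sigma^{1/4})\}$. By \eqref{eq:ball2} and Markov's
inequality, $|S'|\le\exp(-c\sigma^{1/4})$ outside a rare event.
Lemma~\ref{lem:analytic} gives $\int(\log|g|)^2\le(k\Lambda)^C$. Using
Cauchy--Schwarz on $S'$ we get
\[
\int\log|g|\ge J_\tau-\log2-|S|\big(\log2\tau+\sigma^{1/4}\big)
-|S'|^{1/2}(k\Lambda)^C\ge\log\sigma-C,
\]
which is \eqref{eq:jensen}.

We may now assume \eqref{eq:jensen} for all $\delta=2^j/N$ in the allowed
range. We select the roots with $i\le N$ and $r_i>1/N$, and must show that
their $r_i$ add up to at least $\frac12\log N-C$. This is clear if
$r_N\ge(\log N)/N$. If $r_N\le1/N$, it follows from \eqref{eq:jensen} with
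$\delta=1/N$. In the remaining case take $\delta=2^j/N$ with
$\delta/2<r_N\le\delta$. Then
\[
\sum_{i\le N}r_i\ge\sum_i(r_i-\delta)^++\frac{N\delta}2
\ge\tfrac12\log N-\tfrac j2\log2+2^{j-1}-C\ge\tfrac12\log N-C.\qedhere
\]
\end{proof}

We also need these roots to be simple, in a quantitative sense. Michelen and
Yakir \cite{MY} showed, by a perturbation argument, that a random power
series almost surely has no double zeros in the punctured disc. We too expose
the coefficients gradually, and we keep track of the multiple roots by the
Riemann--Hurwitz formula.

\begin{lemma}\label{lem:simple}
Outside a rare event, every root $\alpha$ of $f$ with $|\alpha|\ge e^{1/N}$
satisfies $|g'(1/\alpha)|\ge|\alpha|^{-k}$.
\end{lemma}
\begin{proof}
Put $b=\lceil2N\log(2L+2)\rceil$, $s=\lfloor\sqrt k\rfloor$ and
$a_j=\lceil k/2\rceil+jb$, so that $a_{s+1}\le k$. Let $g_j$ be $g$ with the
terms of degrees $a_{j+1},\ldots,a_s$ deleted. Thus $g_s=g$.

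Fix a net of mesh $(k\Lambda)^{-C_0}$ in the annulus
$e^{-1/N}\le|z|\le e^{-1/(2N)}$, with $C_0$ large. By \eqref{eq:ball2},
outside a rare event $|g_0|\ge e^{-\sqrt k}$ on the net. Condition on such a
$g_0$. By Lemma~\ref{lem:analytic}, there is a circle centred at $0$, in the
middle third of the annulus, at distance at least $(k\Lambda)^{-C}$ from the
zeros of $g_0$. Within half that distance of the circle, the gradient of
$\log|g_0|$ is at most $(k\Lambda)^{C'}$. So if $C_0$ is large enough,
$|g_0|\ge e^{-\sqrt k-1}$ on the circle. Let $U$ be the open disc it bounds,
and let $Z\le4N\Lambda$ be the number of zeros of $g_0$ in $U$.

Put $\psi_j=g_j/z^{a_{j+1}}$ for $0\le j\le s$. On $\partial U$ we have
$|z|^{k/2}\le\exp(-k^{3/4}/4)$. By Rouch\'e's theorem, $\psi_j$ takes every
value $w$ with $|w|\le L+1$ exactly $Z$ times in $U$, and never on
$\partial U$. Hence, for each open disc $D\subseteq D_0=\{|w|<L+1\}$, the map
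$\psi_j$ from $\Omega=U\cap\psi_j^{-1}(D)$ to $D$ is proper of degree $Z$. By
the Riemann--Hurwitz formula it has $Z-\chi(\Omega)$ critical points, counted
with multiplicity. By the maximum principle, every bounded component of
$\CC\smallsetminus\Omega$ contains the pole $0$. So the Euler characteristic
$\chi(\Omega)$ is the number of components of $\Omega$, less one if $\Omega$
separates $0$ from $\infty$.

Let $\kappa_j$ be the number of critical points of $\psi_j$ in
$\Omega_j=U\cap\psi_j^{-1}(D_0)$. Let $j<s$ and $\xi=\xi_{a_{j+1}}$. Since
$\psi_{j+1}=(\psi_j+\xi)/z^b$, and $|z|^b\le1/(2L+2)$ in $U$, we have
\[
\Omega_{j+1}\subseteq\Omega'=\{z\in U:|\psi_j(z)+\xi|<\tfrac12\}.
\]
Every component of $\Omega'$ contains a zero of $\psi_j+\xi$, and so meets
$\Omega_{j+1}$. If $\Omega_{j+1}$ separates $0$ from $\infty$, then so does
$\Omega'$. It follows that $\chi(\Omega_{j+1})\ge\chi(\Omega')$. In other
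words, $\kappa_{j+1}$ is at most the number of critical points of $\psi_j$ in
$\Omega'$. The sets $\Omega'$ for the different values of $\xi$ are disjoint
subsets of $\Omega_j$, so
\[
\EE(\kappa_{j+1}\mid g_j)\le\beta\kappa_j.
\]
As $\kappa_0\le Z$, we get $\PP(\kappa_s>0)\le Z\beta^s$, so this event is
rare.

Suppose $\kappa_s=0$. Then $\psi_s\colon\Omega_s\to D_0$ is an unbranched
covering, so it has an inverse branch $D_0\to U$ sending $0$ to $1/\alpha$.
Cauchy's estimate for this branch gives $|\psi_s'(1/\alpha)|\ge1$, that is,
$|g'(1/\alpha)|\ge|\alpha|^{-a_{s+1}}\ge|\alpha|^{-k}$.
\end{proof}

The next lemma is deterministic, and is the heart of the proof. The idea of
bounding a discriminant through a well chosen basis of monic polynomials goes
back to Fekete \cite{Fe}.

\begin{lemma}\label{lem:disc}
Let $f\in\ZZ[X]$ be monic of degree $n$ with $\|f\|_1\le e^\Lambda$, and let
$g(z)=z^nf(1/z)$. Let $\mR$ be a set of at most $N$ roots of $f$, each
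satisfying $|\alpha|\ge e^{1/N}$ and $|g'(1/\alpha)|\ge|\alpha|^{-k}$, and put
$P=\prod_{\alpha\in\mR}|\alpha|$. Then there are at most $2^N\Lambda^{14}$
polynomials $h\in\ZZ[X]$ with
\[
\deg h<k,\qquad\|h\|_2\le P/100,\qquad\|f+h\|_1\le e^\Lambda,
\]
for which $f+h$ has an irreducible factor of degree in $[n/\Lambda^6,n/2]$.
\end{lemma}
\begin{proof}
All roots of $f$ and of $f+h$ have modulus at most $e^\Lambda$. Put
$\rho=e^{-2k\Lambda}$ and let $\alpha\in\mR$. In the unit disc
$|g''|\le e^{3\Lambda}$, so for $|z-1/\alpha|\le\rho$ we have
\[
|g(z)|\ge\tfrac12e^{-k\Lambda}|z-1/\alpha|,\qquad
|z^nh(1/z)|\le4e^{(k+1)\Lambda}|\alpha|^{-n}.
\]
Note that $|\alpha|^{-n}\le\exp(-n^{0.99})$, while $k\Lambda\le n^{0.02}$. By
Rouch\'e's theorem $g(z)+z^nh(1/z)$ has exactly one zero in this disc. Its
inverse is a root $\alpha(h)$ of $f+h$, and
\begin{equation}\label{eq:pinned}
|\alpha(h)-\alpha|\le e^{3k\Lambda}|\alpha|^{-n},\qquad
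|y-\alpha|\ge\rho\ \text{ for all other roots $y$ of $f+h$.}
\end{equation}
Different $\alpha$ give different $\alpha(h)$.

To each $h$ attach a monic irreducible factor as in the statement, and the
set of $\alpha\in\mR$ for which $\alpha(h)$ is a root of this factor. If the
lemma fails, there are $q=\lceil\Lambda^{14}\rceil$ polynomials
$h_1,\ldots,h_q$ with the same set $\mR_0\subseteq\mR$. Their factors
$A_1,\ldots,A_q$ are distinct, because $\deg(h_i-h_j)<k<\deg A_i$.
Lemma~\ref{lem:equi} applies to each $A_i$. Split the roots of
$A_1\cdots A_q$ into
\[
\mX=\{\alpha(h_i):\alpha\in\mR_0,\ 1\le i\le q\}
\]
and the remaining set $\mY$. All the regular roots lie in $\mY$, and
$M=|\mY|$ satisfies $qn/(2\Lambda^6)\le M\le qn/2$. For a finite set, write
$V$ for the product of the distances over its unordered pairs. The
discriminant of $A_1\cdots A_q$ is a non-zero integer, so
\begin{equation}\label{eq:disc}
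0\le\log V(\mX)+\sum_{x\in\mX,\,y\in\mY}\log|x-y|+\log V(\mY).
\end{equation}

\subsubsection*{The first two terms}
Put $P_0=\prod_{\alpha\in\mR_0}|\alpha|\le e^\Lambda$. By \eqref{eq:pinned},
\[
\log V(\mX)\le-\binom q2n\log P_0+O(q^2N^2k\Lambda).
\]
For $x=\alpha(h_i)\in\mX$, apply Lemma~\ref{lem:equi} to
$\Theta(y)=\log|x-y|$, with $\lambda=O(n^{0.01})$. The mean of $\Theta$ on
the unit circle is $\log|x|=\log|\alpha|+O(1/n)$, and each irregular $y$
contributes at most $\Lambda+1$. Since every $A_j$ has degree at most $n/2$,
\[
\sum_{y\in\mY}\log|x-y|\le\frac{qn}2\log|\alpha|+O(qn^{0.71}).
\]
Summing over $x$ gives $\frac12q^2n\log P_0+O(q^2n^{0.72})$. The leading
terms cancel, so the first two terms of \eqref{eq:disc} add up to at most
$qn\Lambda+O(q^2n^{0.72})$.

\subsubsection*{The third term}
Reflect the roots in $\mR$ into the unit disc, by setting
\[
F(z)=f(z)\prod_{\alpha\in\mR}\frac{z-1/\bar\alpha}{z-\alpha}.
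\]
This is a monic complex polynomial of degree $n$. On the unit circle the
product has modulus exactly $1/P$, and at regular points it has modulus
$(1+O(N^2n^{-1/2}))/P$.

Let $y\in\mY$ be a root of $A_i$, so that $f(y)=-h_i(y)$. If $y$ is regular,
then $\log^+(e|F(y)|)\le|F(y)|\le2|h_i(y)|/P$. In any case $y$ is not
$\alpha(h_i)$ for any $\alpha\in\mR$, by the definitions of $\mR_0$ and
$\mY$. So \eqref{eq:pinned} gives $\log^+(e|F(y)|)=O(Nk\Lambda)$. Now apply
Lemma~\ref{lem:equi} to $\Theta=|h_i|/P$, with $\lambda=O(k^2)$. The mean of
$\Theta$ on the unit circle is at most $\|h_i\|_2/P\le1/100$. Hence
\begin{equation}\label{eq:Fsmall}
\sum_{y\in\mY}\log^+(e|F(y)|)\le M/10.
\end{equation}

For $0\le j<M$ write $j=a+bn$ with $0\le a<n$. Then $z^aF(z)^b$ is monic of
degree $j$. So the matrix with entries $y^a(eF(y))^b$, indexed by $y\in\mY$
and $j$, has determinant of modulus
$V(\mY)\exp\big(\sum_j\lfloor j/n\rfloor\big)$. The row of $y$ has norm at
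most
\[
\sqrt M\,\max(1,|y|)^n\max(1,e|F(y)|)^{M/n}.
\]
Hadamard's inequality, \eqref{eq:Fsmall} and $\mu(A_i)\le\Lambda$ give
\[
\log V(\mY)\le-\frac{M^2}{2n}+2M+\frac M2\log M+qn\Lambda+\frac{M^2}{10n}
\le-\frac{q^2n}{10\Lambda^{12}}+O(qn\Lambda).
\]
Insert these bounds in \eqref{eq:disc} and divide by $q^2n$. We get
$\Lambda^{-12}=O(\Lambda^{-13}+n^{-0.28})$, contradicting \eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ordinary}]
Replacing $k$ by $\min(k,\lfloor n^{1/100}\rfloor)$ affects only the
constants, so we may assume \eqref{eq:range}. By conditioning we may assume
$I=E_k$. By Lemma~\ref{lem:large roots}, outside a rare event $f$ has a root
of modulus greater than $1$, and hence an ordinary factor. If it has two,
then one of them has degree at most $n/2$. Call a polynomial \emph{bad} if it
has an irreducible factor of degree in $[n/\Lambda^6,n/2]$. By
Lemma~\ref{lem:small}, it suffices to show that the event that $f$ is bad is
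rare.

Put $t=\lceil N/\sqrt{\log k}\,\rceil$. Choose a uniform $t$-element subset
of $\{0,\ldots,k-1\}$, and resample the coefficients of $f$ in these
positions. The result $f+h$ has the same law as $f$, so we may estimate the
probability that $f+h$ is bad.

Condition on an $f$ satisfying the conclusions of
Lemmas~\ref{lem:large roots} and~\ref{lem:simple}. These provide a set $\mR$
as in Lemma~\ref{lem:disc} with $P\ge c\sqrt N$, and so
$\|h\|_2\le2L\sqrt t\le P/100$. Thus $f+h$ is bad for at most
$2^N\Lambda^{14}$ values of $h$. The resampled coefficients change
independently, each with probability at least $1-\beta$. So, except with
probability $e^{-ct}$, the polynomial $h$ has at least $j_0=(1-\beta)t/2$
non-zero coefficients. Any given such $h$ has probability at most
$(t/k)^{j_0}$, since the chosen subset must contain its support. The
conditional probability that $f+h$ is bad is therefore at most
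\[
e^{-ct}+2^N\Lambda^{14}(t/k)^{j_0}
\le e^{-ct}+2^N\Lambda^{14}e^{-cN\sqrt{\log k}}\le Ce^{-k^{1/5}}.\qedhere
\]
\end{proof}

\subsection{The cyclotomic factors}
We now drop \eqref{eq:range}, and let constants depend also on $\eps$ and
$B$. Let $\Phi_m$ be the $m$th cyclotomic polynomial. Its degree $\varphi(m)$
is at least $\sqrt{m/2}$ and at least $cm/\log 2m$.

The next lemma is the source of the constant $\frac12$. It uses the Galois
action $\omega\mapsto\omega^a$ on roots of unity, a device familiar from
\cite{BS}.

\begin{lemma}\label{lem:count}
Let $f$ be random on $I$, with $|I|=O(\log n)$. Then there are at most
$\sqrt n\log^4n$ integers $m$ such that $\Phi_m$ divides some value of $f$.
\end{lemma}
\begin{proof}
Let $s=|I|+1$, and let $u_1,\ldots,u_s$ be the polynomial
$X^n+\sum_{i\notin I}\zeta_iX^i$ together with the monomials $X^i$, $i\in I$.
They have distinct degrees. For distinct primes $a_1,\ldots,a_s$ put
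$W=\det\big(u_j(X^{a_i})\big)$. By the rearrangement inequality, exactly one
term in the expansion of the determinant has the maximal degree. So $W\ne0$,
and $\deg W\le n\sum a_i$.

Suppose that $\Phi_m$ divides a value of $f$, and that no $a_i$ divides $m$.
This value is a non-trivial combination of the $u_j$ which vanishes at all
$\omega^{a_i}$, for each root $\omega$ of $\Phi_m$. Hence $\Phi_m\mid W$.

Take $\lceil4\log n\rceil$ disjoint sets of $s$ primes below $\log^3n$. Since
$m\le2n^2$, one of these sets contains no divisor of $m$. So the set $\mM$ of
the $m$ in question satisfies
\[
c|\mM|^2/\log n\le\sum_{m\in\mM}\varphi(m)=O(n\log^5n).\qedhere
\]
\end{proof}

Write $p(f)$ for the probability of the value taken by $f$. Then $-\log p(f)$
is a sum of $|I|$ independent variables of bounded variance, and its mean is
$\Ent(f)$. If $|I|=O(\log n)$, Chebyshev's inequality gives
\begin{equation}\label{eq:typical}
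\PP\big(|\log p(f)+\Ent(f)|>\tfrac\eps2\log n\big)\le C/\log n.
\end{equation}
Note also that an admissible variable has entropy at least
$\gamma=\log(1/\beta)$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
We may assume $\eps\le\frac12$. Theorem~\ref{thm:ordinary} applies, since
$\Lambda=O(\log n)$. So it suffices to show that $f$ has a cyclotomic factor
with probability $O(k^{-1/2})$.

Suppose that $\varphi(m)\le k$. The sums $S_j=\sum_{i\equiv j\ (m)}\zeta_i$,
$0\le j<m$, are independent. If $\Phi_m\mid f$, then those with
$j<\varphi(m)$ are determined by the others. Each of them has atoms of mass
at most $\beta$, and $S_0$ has atoms of mass at most $C\sqrt{m/k}$ by the
Kolmogorov--Rogozin inequality. So these $m$ contribute at most
\[
Ck^{-1/2}\sum_m\sqrt m\,\beta^{\varphi(m)-1}=O(k^{-1/2}).
\]

Suppose from now on that $\varphi(m)>k$. Then $\PP(\Phi_m\mid f)\le\beta^k$,
as the lowest $k$ coefficients are determined by the others. Only $m\le2n^2$
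can occur, so we are done if $k\ge(3/\gamma)\log n$. Assume the contrary. By
conditioning on some coefficients outside $E_k$, we may assume that
$|I|\le\lceil(6/\gamma)\log n\rceil$, without losing the entropy assumption.

Let $\Pi\le4^{|I|}$ be the product of the primes up to $|I|$. Call $m$
\emph{resonant} if $m\mid(i-j)\Pi$ for some distinct $i,j\in I$. By the
divisor bound there are at most $\exp(C_1\log n/\log\log n)$ resonant $m$,
where $C_1$ depends only on $\beta$. With $K=2C_1/\gamma$, they contribute at
most $\beta^{k/2}$.

Mann's theorem \cite{Ma} concerns a vanishing rational combination of $r$
roots of unity in which no proper non-empty subsum vanishes. It says that the
order of the ratio of any two of these roots divides the product of the
primes up to $r$. So if $m$ is not resonant and $\Phi_m(\omega)=0$, then the
$\omega^i$, $i\in I$, are linearly independent over $\QQ$. Hence $\Phi_m$
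divides at most one value of $f$. By Lemma~\ref{lem:count}, the non-resonant
$m$ account for at most $\sqrt n\log^4n$ values. By \eqref{eq:typical}, the
total probability of these values is at most
\[
n^{-\eps/2}\log^4n+C/\log n=O(k^{-1/2}).\qedhere
\]
\end{proof}

For part (b) we give each typical value of $f$ a cyclotomic factor of its
own. This calls for a Chinese remainder theorem with small solutions.

\begin{lemma}\label{lem:crt}
There is an absolute constant $B_0$ with the following property. For $\eta>0$
and $\ell>\ell_0(\eta)$ there is a set $\mM$ of at least $\ell^{1/2-\eta}$
squarefree integers $m\le\sqrt\ell$, with no prime factor above $\ell^\eta$,
such that every system
\[
R\equiv v_m\pmod{\Phi_m}\quad(m\in\mM),\qquad
v_m\in\ZZ[X],\quad\|v_m\|_1\le\ell,
\]
has a solution $R\in\ZZ[X]$ with $\deg R<\ell$ and $\|R\|_2\le\ell^{B_0}$.
\end{lemma}
\begin{proof}
In this proof $c$ and $C$ are absolute. Fix an integer $r\ge3$ with
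$3/(2r+2)\le\eta$. Put $y=\ell^{1/(2r+2)}$, and let $p_1,\ldots,p_T$ be the
primes up to $y$. Let $\mM$ consist of the products $p_{i_1}\cdots p_{i_r}$
of distinct primes for which $i_1+\dots+i_r$ lies in the most popular class
modulo $T$. Then $|\mM|\ge\binom Tr/T\ge y^{r-2}\ge\ell^{1/2-\eta}$. Put
$Q=\prod_{m\in\mM}\Phi_m$. Since $m\le y^r$, we have $\deg Q\le\ell/y^2$, and
the arguments of the roots of $Q$ are at least $2\pi y^2/\ell$ apart.

We need two facts. First, for $m>b$ the number $|\Res(\Phi_m,\Phi_b)|$ is
$p^{\varphi(b)}$ if $m/b$ is a power of a prime $p$, and is $1$ otherwise
\cite{Ap}. So the $\Phi_m$, $m\in\mM$, are pairwise comaximal in $\ZZ[X]$.
Given $b$, the congruence condition allows at most one $m\in\mM$ with $m/b$ a
prime. For each prime $p\mid b$, there are at most two $m\in\mM$ with $b/m$ a
power of $p$. Writing $Q_b=Q/\gcd(Q,\Phi_b)$, we conclude that
\begin{equation}\label{eq:res}
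|\Res(Q_b,\Phi_b)|\le(yb^2)^{\varphi(b)}.
\end{equation}

Second, take points on the unit circle whose arguments are at least
$\pi y^2/\ell$ apart. Then any vector $v$ of values at these points is
interpolated by a complex polynomial of degree less than
$J=\lfloor\ell/4\rfloor$ and Euclidean norm at most $\|v\|_2$. Indeed, the
Gram matrix of the vectors $(\omega^j)_{j<J}$ has $J$ on the diagonal, and
the other entries of a row have total modulus $O(\ell y^{-2}\log\ell)$. So
its eigenvalues are at least $1$.

By the first fact our system has an integer solution of degree less than
$\ell$. By the second, after taking real parts, it has a real solution of
degree less than $\ell$ and norm at most $\ell^{3/2}$. Their difference lies
in the real span of the lattice $\mL$ of integer multiples of $Q$ of degree
less than $\ell$. It therefore suffices to bound the covering radius of $\mL$
by $\ell^C$. By the transference theorem \cite{Ba}, the covering radius times
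the length of a shortest non-zero dual vector is at most $\ell/2$. So let
$\lambda\colon\mL\to\ZZ$ be a non-zero homomorphism, extended linearly. We
must show that its norm is at least $\ell^{-C}$, and we may assume
$\|\lambda\|<1/\ell$.

By the box principle, $Q$ has a multiple $S$ with coefficients $0,\pm1$, with
$S(0)\ne0$, and of degree $O(\deg Q\cdot\log\ell)$. For each prime
$a\in(y,2y]$, the polynomial $S(X^a)$ is a multiple of $Q$ of degree at most
$\ell/4$. On each $X^jS(X^a)$ of degree less than $\ell$, the value of
$\lambda$ is an integer of modulus less than $1$, hence zero. These
polynomials span all the multiples of $G=\gcd_aS(X^a)$ of degree less than
$\ell$. (Write such a multiple as $\sum u_aS(X^a)$, fix $a_0$, and reduce the
$u_a$ with $a\ne a_0$ modulo $S(X^{a_0})$.) So $\lambda$ vanishes on these
multiples.

All the roots of $G$ are roots of unity. For any other root $\alpha$, the
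numbers $\alpha^a$ would have distinct Weil heights, and so would be roots of
distinct ordinary factors of $S$. Then \eqref{eq:dob} would give
$\mu(S)\ge cy/\log^4\ell>\log\ell$, which is impossible.

Let $\Psi\in\ZZ[X]$ be a monic divisor of $G/Q$, of the least possible degree
$s$, such that $u\mapsto\lambda(Qu)$ factors through $\QQ[X]/(\Psi)$. Then
$1\le s\le\ell/4$. The radical of the form $(u,v)\mapsto\lambda(Quv)$ on this
ring is an ideal on which our functional vanishes, so it is zero by
minimality. Hence $\det(\lambda(QX^{i+j}))_{0\le i,j<s}$ is a non-zero
integer. Let $u\in\CC[X]$ satisfy $\deg(Qu)\le\ell/4$. Replacing $Q$ by $Qu$
multiplies this determinant by $\prod_{\Psi(\nu)=0}u(\nu)$, the roots being
counted with multiplicity. By Hadamard's inequality,
\begin{equation}\label{eq:hankel}
\prod_{\Psi(\nu)=0}|u(\nu)|\le\big(\sqrt\ell\,\|\lambda\|\,\|Qu\|_2\big)^s.
\end{equation}

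It remains to choose $u$. Let $\nu$ be a root of $\Psi$, of order
$b\le2\ell^2$, and let $\omega$ be a root of $Q$ nearest to $\nu$.
Interpolate the value $1$ at $\nu$ and the value $0$ at the roots of $Q$
other than $\omega$, and multiply by $X-\omega$. This gives a polynomial
$Qu_\nu$ of degree at most $\ell/4$ and norm at most $2$. If $b\notin\mM$,
then $u_\nu(\nu)=(\nu-\omega)/Q(\nu)$, and $|\nu-\omega|\ge\ell^{-3}$. If
$b\in\mM$, then $u_\nu(\nu)=1/(\Phi_b'(\nu)Q_b(\nu))$, and $\Phi_b'(\nu)$
divides $b$ in $\ZZ[\nu]$. In both cases \eqref{eq:res} shows that the
product of $|u_\nu(\nu)|$ over the roots of $\Phi_b$ is at least
$\ell^{-C\varphi(b)}$.

Let $u=\sum_\nu\theta_\nu u_\nu$, where $\nu$ runs over the distinct roots of
$\Psi$ and the $\theta_\nu$ are independent and uniform on the unit circle.
Then $\|Qu\|_2\le\ell$, and Jensen's formula gives
$\EE\log|u(\nu)|\ge\log|u_\nu(\nu)|$. So for some choice of the $\theta_\nu$
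the left side of \eqref{eq:hankel} is at least $\ell^{-Cs}$. Hence
$\|\lambda\|\ge\ell^{-C-2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We have $|I|\le\gamma^{-1}\log n$, so $\{0,\ldots,n-1\}\smallsetminus I$
contains an interval $\{a,\ldots,a+\ell-1\}$ with $\ell\ge cn/\log n$. By
\eqref{eq:typical}, except with probability $C/\log n$ the polynomial
$X^n+\sum_{i\in I}\zeta_iX^i$ belongs to a fixed set of at most
$n^{1/2-\eps/2}$ values.

Apply Lemma~\ref{lem:crt} with $\eta=\eps/4$. Assign to each value $w$ in
this set its own $m\in\mM$, and put $v_m=-X^{(m-1)a}w$. For unused $m$ put
$v_m=0$. The solution $R$ satisfies $\Phi_m\mid w+X^aR$ for every such pair
$w,m$, and $\deg\Phi_m<n$. So it suffices to take the fixed coefficients of
$f$ to be those of $X^aR$.
\end{proof}

\section{Remarks about the positions and the fixed coefficients}
\label{sec:open}
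\begin{conjecture*}
Let $f$ be random on an arbitrary set $I$ with $|I|\ge\log n$, and let its
fixed coefficients be bounded by $n^B$. Then
\[
\lim_{n\to\infty}\PP(f\text{ has at most one ordinary factor})=1.
\]
\end{conjecture*}

Our method does not reach this. If the adversary controls the top
coefficients, then $f$ may have no roots far outside the unit circle, and
Lemma~\ref{lem:disc} has nothing to work with.

The conjecture is restricted to ordinary factors because
Theorem~\ref{thm:main}(a) is false for arbitrary $I$, even if the entropy is
a large power of $\log n$. To see this, fix $A\ge1$, and put
$J=\lceil\log^An\rceil$ and $\ell=J^3$. Take $\eta$ in Lemma~\ref{lem:crt} so
small that $|\mM|>J$ and $\ell^\eta\le\frac14\log n$. Let $\Delta$ be the
product of the primes up to $\frac14\log n$. Then $\ell<\Delta\le\sqrt n$,
and every $m\in\mM$ divides $\Delta$. Put uniform $0,1$ coefficients on
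$I=\{\Delta,2\Delta,\ldots,J\Delta\}$. Modulo each $\Phi_m$, the random part
of $f$ is then just the number $j\in\{0,\ldots,J\}$ of ones. Choose distinct
$m_0,\ldots,m_J\in\mM$. The lemma gives an $R$ such that
$\Phi_{m_j}\mid X^n+XR+1+j$ for all $j$. So
\[
f=X^n+\sum_{i\in I}\zeta_iX^i+XR+1
\]
is reducible for every choice of its random coefficients.

Finally, the examples in Theorem~\ref{thm:main}(b) have polynomial height,
and we do not know whether bounded height suffices. The answer depends on the
alphabet allowed. If all the coefficients are odd and $\Phi_m\mid f$, then
reduction modulo $2$ shows that the odd part of $m$ divides $n+1$. There are
only $\exp(O(\log n/\log\log n))$ such $m\le2n^2$, and they can be treated
like the resonant ones. So for $\pm1$ coefficients
Theorem~\ref{thm:main}(a) holds without the entropy assumption, once $K$ is
large enough.

\end{document}
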